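\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\title[Subvarieties of codimension two]{B\'ezout and Lefschetz theorems
for smooth subvarieties of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a smooth complex projective variety of dimension at least four
and Picard number one. We prove that, apart from finitely many families,
any two smooth subvarieties of codimension two of $V$ meet, the fundamental
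group of each of them maps onto that of $V$, and their preimages under
surjective morphisms are connected. Nothing is assumed about the normal
bundles, the tangent bundle of $V$, or $H^4(V)$. The first statement comes
from an inequality of Hodge index type: a smooth surface $X$ of degree $d$
on a fourfold of degree $t$ and Picard number one satisfies
$X^2\le \frac{15}{8}d^2/t+O(d^{5/3})$. We also prove a Zariski--Lefschetz
theorem, with no transversality hypothesis, for smooth surfaces in $\PP^4$.
\end{abstract}

\maketitle

\section{Introduction}

Smooth subvarieties of low codimension are expected to resemble complete
intersections. One precise form of this expectation is the theorem of
Ellingsrud and Peskine \cite{EP}: smooth surfaces of large degree in $\PP^4$
are of general type. Ciliberto and Di Gennaro \cite{CD1} showed that $\PP^4$
may be replaced by any smooth fourfold of Picard number one. Higher
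dimensions are treated in \cite{BOSS}, \cite{S}, \cite{CD2}, and the
canonical map in \cite{EF} and by Beorchia, Ciliberto and Di Gennaro
\cite{BCD}.

These results describe the intrinsic geometry of the subvariety $X$. Here we
study how $X$ sits in the ambient variety $V$. On a fourfold of degree $t$,
the arguments of \cite{CD1} and \cite{BCD} start from the lower bound
$X^2\ge d^2/t$, where $d=\deg X$. We show that smoothness forces an upper
bound of the same order, with a constant smaller than $2$. The same estimate
yields the theorems of B\'ezout and Lefschetz for $X$.

\begin{theorem}\label{main}
Let $V\subset\PP^r$ be a smooth, irreducible variety of dimension
$n+2\ge4$ and degree $t$, with hyperplane class $H$. Assume that $NS(V)$ has
rank $1$. Then every smooth, irreducible subvariety $X\subset V$ of dimension
$n$ and degree $d$ satisfies
\[
\frac{d^2}{t}\ \le\ X^2\cdot H^{n-2}\ \le\
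\frac{15}{8}\cdot\frac{d^2}{t}+O(d^{5/3}).\tag{0.1.1}
\]
Moreover there is an integer $d_0$, depending only on $V$, such that the
following hold for all such subvarieties $X$, $Y$ of degree at least $d_0$.
\begin{itemize}
\item[(a)] $X\cdot Y\cdot H^{n-2}\ge \deg(X)\deg(Y)/(9t)$.
\item[(b)] The map $\pi_1(X)\to\pi_1(V)$ is surjective.
\item[(c)] If $f:Z\to V$ is a surjective morphism from an irreducible
projective variety, then $f^{-1}(X)$ is connected.
\end{itemize}
\end{theorem}

\begin{corollary}
Let $V$ be as in Theorem \ref{main}. Outside finitely many components of the
Hilbert scheme, any two smooth, irreducible subvarieties of codimension two
of $V$ meet, and each of them has connected preimage in the universal
covering of $V$.
\end{corollary}

Statement (b) survives the removal of a divisor of small degree. In this form
it has content even for $\PP^4$.

\begin{theorem}\label{open}
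Let $V$ be as in Theorem \ref{main}, with $n=2$. There is an integer
$\lambda\ge2$, depending only on $V$, with the following property. Let
$b\ge1$, and let $X\subset V$ be a smooth, irreducible surface of degree
$d>(\lambda b)^2$ which lies on no member of $|jH|$ with $j<\lambda b$. Then
for every $B\in|bH|$ the map
\[
\pi_1(X\setminus B)\longrightarrow\pi_1(V\setminus B)
\]
is surjective. For $V=\PP^4$ one may take $\lambda=126$.
\end{theorem}

The singularities of $B$ and the position of $X$ with respect to $B$ are
arbitrary. In particular, the preimage of $X$ in any irreducible finite
covering of $V$ which is \'etale outside $B$ is irreducible.

Results like (a), (b), (c) are classical when $V$ is a projective space, and
have versions for other homogeneous varieties, where $X$ can be moved by a
group (see \cite{FH}, \cite{F}). On an arbitrary $V$, the results we know of
assume that $X$ moves in a large family \cite{Hal}, or that its normal bundle
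is positive. Hartshorne \cite{H2} conjectured that subvarieties of
complementary dimensions with ample normal bundles meet. For ample normal
bundle, the image of $\pi_1(X)$ has finite index, by Nori \cite{N} in
codimension one and by Napier and Ramachandran \cite{NR} in general. In
Theorem \ref{main} we assume only smoothness and large degree, and we obtain
surjectivity. The theorem applies, for instance, to every smooth complete
intersection of dimension at least $4$, whatever its algebraic cycles, to the
free finite quotients of these, and to abelian varieties and compact ball
quotients of Picard number one in the same dimensions.

Upper bounds for $X^2$ have been studied on the quadric $G(1,3)$. There
Gross \cite{G} proved $a_1=O(a_2^{4/3})$ for the bidegree $(a_1,a_2)$ of a
smooth surface, and the conjecture of Dolgachev and Reider predicts
$a_1\le3a_2$. In this special case (0.1.1) gives $a_1\le30a_2$ in large
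degree. On a general fourfold, the closest inequality we know is the reverse
Khovanskii--Teissier inequality of \cite{LX} and \cite{JL}, which concerns
products of nef divisors.

Both theorems are deduced from the following estimate.

\begin{theorem}\label{key}
Let $X$ be a smooth projective surface, $H$ a very ample divisor, and
$d=H^2$. Let $\EE$ be a globally generated vector bundle of rank two, with
$M=c_1(\EE)$ and $\sigma=c_2(\EE)>0$. Then $H^0(X,S^i\EE^*(j))=0$ whenever
$i\sigma>j\,M\cdot H$, and
\[
\limsup_{j\to\infty}\ \frac{24}{j^4}\sum_{i\ge0}h^0(X,S^i\EE^*(j))\ \le\
\frac{3(M^2+\sigma)}{2M^2+\sigma}\cdot\frac{d^2}{\sigma}.\tag{0.4.1}
\]
\end{theorem}

Here is the plan of the proof. If $\EE$ is the normal bundle of a surface $X$
in a fourfold $V$, the sum in (0.4.1) bounds the number of sections of
$\OO(j)$ on the formal neighbourhood of $X$, as in \cite{H1}. So the left
hand side is at least $t$, and at least $2t$ if $X$ lifts to a nontrivial
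covering. Since $M^2\ge\sigma$, the first factor on the right is at most $2$.
This value is attained by a plane in a quadric, and it is exactly the value
at which the proofs of (a), (b) and (c) break down. The Miyaoka--Yau
inequality, which plays a similar role in \cite{EF} and \cite{BCD}, gives
$2M^2\ge3\sigma$ after a bounded twist. This lowers $2$ to $15/8$.

We prove Theorem \ref{key} in Section 1, by Zariski decompositions on the
blow-up of the zeros of a section of $\EE$. The way we slice volumes is
borrowed from the theory of Okounkov bodies \cite{LM}, \cite{JL}. In Section
2 we treat surfaces lying on no divisor of small degree, and we handle
infinite coverings by the $L^2$ method of \cite{NR}. In Section 3 we treat
the remaining surfaces by Castelnuovo--Halphen theory, following \cite{EP}
and \cite{CD2}. Section 4 reduces higher dimensions to surfaces, and shows
that the hypotheses cannot be dropped.

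We do not know the best constant in (0.1.1). Our methods do not settle the
conjectured boundedness of $n$-folds not of general type in $\PP^{2n}$ for
$n\ge3$, nor the question in \cite{BCD} on surfaces in $\PP^4$ with
$p_g\le d^2/6$.

\subsection*{Notation}
We work over $\mathbf C$, and $\pi_1$ is the topological fundamental group.
We write $\mathcal F(j)=\mathcal F\otimes\OO(jH)$. For a smooth, irreducible
surface $X$ on a fourfold $V$, we denote by $d$ its degree, by $g$ its
sectional genus and by $N$ its normal bundle, so that $X^2=c_2(N)$. Unless we
say otherwise, the constants in $O(\cdot)$ depend only on $V\subset\PP^r$.

We use the following facts on a smooth projective surface. The volume
function is continuous. If $D$ is a big $\mathbf R$-divisor and $P$ is the
positive part of its Zariski decomposition, then $\vol(D)=P^2$, and $\vol$ is
of class $C^1$ near $D$, with derivative $2P\cdot L$ in the direction $L$
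(\cite{BKS}, \cite{BFJ}). If $A$, $L$, $L'$ are nef and $A^2>0$, the
Cauchy--Schwarz inequality in the negative definite space $A^\perp$ gives
\[
A^2\,(L\cdot L')\le 2\,(A\cdot L)(A\cdot L').\tag{$*$}
\]

\section{The proof of Theorem \ref{key}}

Since $\EE$ is globally generated, a general section vanishes on a reduced
set $Z$ of $\sigma$ points, which misses any given curve. There are at most
countably many irreducible curves of negative self-intersection on $X$, and
we choose the section so that $Z$ misses all of them. Let $X'\to X$ be the
blow-up of $Z$, and let $E$ be the sum of the exceptional curves. We denote a
divisor on $X$ and its pull-back by the same letter. As $\II_Z(M)$ is a
quotient of $\EE$, the divisor
\[
G=M-E
\]
is nef. In particular $G^2=M^2-\sigma\ge0$.

The main step is the following lemma, whose proof we postpone for a moment.

\begin{lemma}\label{slice}
Let $D$ be a big $\mathbf R$-divisor on $X$, with positive part $A$. Then
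\[
\int_0^\infty\vol(D-\beta E)\,d\beta\ \le\
\frac{M^2+\sigma}{2M^2+\sigma}\cdot\frac{A^2\,(A\cdot M)}{\sigma}.
\]
\end{lemma}

The symmetric powers of the Koszul resolution of $\II_Z$ are exact sequences
\[
0\to S^{i-1}\EE^*\otimes\OO_X(-M)\to S^i\EE^*\to\II_Z^i\to0 .
\]
By induction on $i$ they give
\[
h^0(X,S^i\EE^*(j))\le\sum_{\substack{\alpha+\beta=i\\ \alpha,\beta\ge0}}
h^0(X',jH-\alpha M-\beta E).
\]
If a term on the right is nonzero, then intersecting with $G$ we find
\[
j\,M\cdot H\ge\alpha M^2+\beta\sigma\ge(\alpha+\beta)\sigma .
\]
This proves the first assertion of the theorem.

The numbers $h^0(X',jH-\alpha M-\beta E)$ are nondecreasing in $j$ and
nonincreasing in $\alpha$ and $\beta$, because $H$, $M$, $E$ are effective.
Fix an integer $k\ge1$. For $j\le kl$ we get
\[
\sum_ih^0(X,S^i\EE^*(j))\le
l^2\sum_{\alpha,\beta\ge0}h^0\bigl(X',l(kH-\alpha M-\beta E)\bigr),
\]
where only a finite set of pairs $(\alpha,\beta)$, independent of $l$,
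contributes. Take $l=\lceil j/k\rceil$, let $j\to\infty$, and then let
$k\to\infty$. We see that the left hand side of (0.4.1) is at most
\[
12\int_0^\infty\!\!\int_0^\infty\vol(H-\alpha M-\beta E)\,d\beta\,d\alpha .
\]
The inner integral vanishes unless $H-\alpha M$ is big. In that case let
$A_\alpha$ be its positive part, and put $v(\alpha)=A_\alpha^2$. Then
$v'=-2A_\alpha\cdot M$, and so
\[
\int A_\alpha^2\,(A_\alpha\cdot M)\,d\alpha
=-\frac12\int vv'\,d\alpha=\frac{d^2}{4}.
\]
Together with Lemma \ref{slice}, this gives (0.4.1).

\begin{proof}[Proof of Lemma \ref{slice}]
Let $F_0=D-A$ be the negative part of $D$. By our choice of $Z$, it is
disjoint from $E$. Suppose that $D-\beta E$ is big, with Zariski
decomposition $P+F$. Then $D=P+(F+\beta E)$, so $F+\beta E\ge F_0$ by the
minimality of the negative part. Hence $F\ge F_0$, and
$\vol(A-\beta E)\ge P^2=\vol(D-\beta E)$. So we may assume $D=A$.

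Put $\ell=A\cdot M/\sigma>0$, and let $[0,T[$ be the set of $\beta\ge0$ for
which $A-\beta E$ is big. For such $\beta$ write the Zariski decomposition
$A-\beta E=P+F$, and put
\[
w(\beta)=P^2,\qquad e(\beta)=\frac{P\cdot E}{\sigma}\ge0 .
\]
We claim that $T\le\ell$ and that
\[
w(\beta)\le A^2\Bigl(1-\frac{\beta}{\ell}\Bigr)
\Bigl(1+\frac{e(\beta)}{\ell}\Bigr).\tag{1.1.1}
\]

First we show that every irreducible curve $\Gamma\subset X'$ satisfies
\[
A\cdot\Gamma\ge\frac{A^2}{2\sigma\ell}\,E\cdot\Gamma.\tag{1.1.2}
\]
This is clear if $E\cdot\Gamma\le0$. Otherwise $\Gamma$ is the strict
transform of a curve $\overline\Gamma$ through a point of $Z$. Then
$\overline\Gamma^2\ge0$, so $\overline\Gamma$ is nef. Since $G$ is nef we
have $E\cdot\Gamma\le M\cdot\overline\Gamma$, and (1.1.2) follows from $(*)$
applied to $A$, $M$, $\overline\Gamma$.

Now $F\cdot E=\sigma(\beta-e)$. Applying (1.1.2) to the components of $F$ we
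obtain
\[
P\cdot A=A^2-F\cdot A\le hA^2,\qquad\text{where}\quad
h=1-\frac{\beta-e}{2\ell}.
\]
Put $k=(P\cdot G)/(A\cdot G)$. We have $A\cdot G=\sigma\ell$ and
$0\le P\cdot G\le(A-\beta E)\cdot G=\sigma(\ell-\beta)$. Therefore
\[
0\le k\le1-\frac\beta\ell\le h,
\]
and in particular $T\le\ell$. The class $P-kA$ is orthogonal to the nonzero
nef class $G$, so $(P-kA)^2\le0$ by the Hodge index theorem. Hence
\[
w\le2k\,P\cdot A-k^2A^2\le A^2k(2h-k).
\]
The function $k(2h-k)$ increases for $k\le h$, so we may replace $k$ by
$1-\beta/\ell$. The result is (1.1.1).

Put $I=\int_0^Tw\,d\beta$. From $w'=-2\sigma e$, $w(0)=A^2$ and
$w(\beta)\to0$ as $\beta\to T$, we get
\[
\int_0^Te\,d\beta=\frac{A^2}{2\sigma},\qquad
\int_0^T\beta e\,d\beta=\frac{I}{2\sigma}.
\]
So integration of (1.1.1) gives
\[
I\le A^2\Bigl(\frac\ell2+\frac{A^2}{2\sigma\ell}-\frac{I}{2\sigma\ell^2}\Bigr).
\]
With $y=A^2/(\sigma\ell^2)$, this reads $I\le A^2\ell\,(1+y)/(2+y)$. Finally
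\[
y=\frac{\sigma A^2}{(A\cdot M)^2}\le\frac{\sigma}{M^2}
\]
by the Hodge index theorem, and $(1+y)/(2+y)$ increases with $y$.
\end{proof}

\section{The proof of Theorem \ref{open}}

In this section and the next, $V$ is a fourfold as in Theorem \ref{main}, and
$X\subset V$ is a smooth, irreducible surface. For an integer $b\ge0$ put
\[
\varphi_b(X)=\limsup_{j\to\infty}\ \frac{24}{j^4}
\sum_{i\ge0}h^0\bigl(X,S^iN^*(j+bi)\bigr)\ \in[0,+\infty].
\]
Clearly $\varphi_0(X)\le\varphi_b(X)$. These numbers control the coverings to
which $X$ lifts.

\begin{proposition}\label{cover}
{\rm(i)} One has $t\le\varphi_0(X)$.

{\rm(ii)} If $\varphi_0(X)<2t$, then $X$ has property {\rm(c)} of Theorem
\ref{main}.

{\rm(iii)} Let $B\in|bH|$ be a divisor not containing $X$, where
$B=\emptyset$ if $b=0$. If $\varphi_b(X)<2t$, then
$\pi_1(X\setminus B)\to\pi_1(V\setminus B)$ is surjective.
\end{proposition}

\begin{proof}
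Put $S_j=H^0(V,\OO_V(j))$, and let $\widehat S_j\supset S_j$ be the space of
sections of $\OO_V(j)$ on the formal completion of $V$ along $X$. Filtering
by the order of vanishing along $X$, we get
$\dim\widehat S_j\le\sum_ih^0(X,S^iN^*(j))$. Since
$\dim S_j\sim tj^4/24$, this proves (i).

(ii) Let $\phi\in\widehat S_e$. For $j\gg0$ the map
$S_j\oplus S_{j-e}\to\widehat S_j$, $(p,p')\mapsto p-p'\phi$, has a kernel,
by comparison of dimensions. So every formal section is a rational section on
$V$.

By normalization and Stein factorization we may assume that $f$ is finite and
$Z$ is normal. Suppose $f^{-1}(X)$ is disconnected. Then the completion of
$f_*\OO_Z$ along $X$ has a global idempotent $\epsilon\ne0,1$. For
$u\in H^0(Z,f^*\OO_V(j))$, the trace $\Tr(\epsilon u)$ lies in
$\widehat S_j$, and so it is rational. Thus $u\mapsto\Tr(\epsilon u)$ defines
a $\mathbf C(V)$-linear form on $\mathbf C(Z)$. It equals
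$u\mapsto\Tr(\eta u)$ for some $\eta\in\mathbf C(Z)$.

Let $x\in X$, and let $K$ be the fraction field of $\widehat\OO_{V,x}$. The
ring $(f_*\OO_Z)_x\otimes\widehat\OO_{V,x}$ embeds in
$\mathbf C(Z)\otimes_{\mathbf C(V)}K$, whose trace form is nondegenerate. So
$\epsilon=\eta$ in this algebra, for every $x$. Hence $\eta$ is an idempotent
of a field, and $\epsilon$ is $0$ or $1$, a contradiction.

(iii) Let $p:\widetilde V\to V\setminus B$ be the connected covering which
corresponds to the image of $\pi_1(X\setminus B)$, and let $k\le\infty$ be
its degree. The inclusion of $X\setminus B$ lifts to $\widetilde V$. Give
$\OO_V(1)$ the Fubini--Study metric, with curvature form $\omega$. Let $R_j$
be the space of square integrable holomorphic $4$-forms on $\widetilde V$
with values in $p^*\OO_V(j)$.

We first bound $\dim R_j$ from above. If $u\in R_j$ vanishes to order $i$
along the lift of $X\setminus B$, its leading term is a holomorphic section
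of $S^iN^*\otimes\OO_V(K_V+jH)$ on $X\setminus B$. Let $\theta$ be an
equation of $B$, and fix finitely many charts covering $V$. For
$x\in X\setminus B$, the coordinate ball with centre $x$ and radius
$c|\theta(x)|$ misses $B$, where $c>0$ is a small constant. So this ball
lifts to $\widetilde V$. By Cauchy's estimates, the derivatives of order $i$
of $u$ at the lift of $x$ are bounded by a multiple of
$|\theta(x)|^{-i-4}$. Hence the product of the leading term with
$\theta^{i+4}$ extends holomorphically to $X$. Choose $c'$ such that
$c'H-K_V$ is base point free. Then
\[
\dim R_j\le\sum_{i\ge0}h^0\bigl(X,S^iN^*(j+c'+4b+bi)\bigr),
\]
and therefore
\[
\limsup_{j\to\infty}\frac{24\dim R_j}{j^4}\le\varphi_b(X)<2t.\tag{2.1.1}
\]

Next we show that $k$ is finite, arguing as in \cite{NR}. Fix
$x\in V\setminus B$, and a smooth function $\psi$ on $V\setminus\{x\}$ equal
to $8\log|z|$ in local coordinates centred at $x$. Take $j$ so large that
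$\dim R_j<\infty$ and $j\omega+\sqrt{-1}\,\partial\bar\partial\psi\ge\omega$.
For $y\in p^{-1}(x)$, let $v$ be a smooth $(4,0)$-form with values in
$p^*\OO_V(j)$, supported in a small ball around $y$, and holomorphic and
nonzero near $y$. The manifold $\widetilde V\setminus p^{-1}(x)$ covers a
quasi-projective manifold, so it carries a complete K\"ahler metric. By the
$L^2$ existence theorem (\cite{D}, Chapter VIII, Theorem 6.1) we can solve
$\bar\partial w=\bar\partial v$ on it, with
$\int|w|^2e^{-\psi\circ p}<\infty$. Near each point of $p^{-1}(x)$ the form
$w$ extends holomorphically, and it vanishes at that point, because
$|z|^{-8}$ is not locally integrable. So $v-w\in R_j$ vanishes at all the
points of $p^{-1}(x)$ except $y$. It follows that $k\le\dim R_j<\infty$.

Now $\widetilde V$ is a Zariski open subset of a smooth projective variety
$V'$, to which $p$ extends as a morphism of degree $k$ onto $V$. The space
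$R_j$ contains $H^0(V',K_{V'}+jp^*H)$, whose dimension is asymptotic to
$ktj^4/24$. By (2.1.1) we conclude that $k=1$.
\end{proof}

We now collect some numerical facts. By the Hard Lefschetz theorem and the
hypothesis on $NS(V)$, the class $X\cdot H$ is a multiple of $H^3$. So
\[
X_0=X-\frac dtH^2
\]
is a primitive real class of type $(2,2)$. By the Hodge--Riemann relations,
the intersection form is positive definite on such classes. As in
\cite{CD1}, we get
\[
X^2=\frac{d^2}{t}+X_0^2\ge\frac{d^2}{t}.\tag{2.2}
\]
\addtocounter{theorem}{1}

\begin{lemma}\label{twist}
There is an integer $\gamma\ge0$, depending only on $V$, such that for every
$X$ the bundle $\EE=N(\gamma)$ is globally generated, and $M=c_1(\EE)$,
$\sigma=c_2(\EE)$ satisfy
\[
2M^2\ge3\sigma,\qquad \sigma\ge X^2,\qquad M\cdot H=2g-2+O(d).
\]
For $V=\PP^4$ one may take $\gamma=0$, and then $M\cdot H=2g-2+4d$.
\end{lemma}

\begin{proof}
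Let $K_V$ be numerically equivalent to $qH$, and put $\nu=c_1(N)=K_X-qH$.
The normal bundle sequence gives
\[
c_2(T_X)=c_2(T_V)\cdot X-X^2+K_X\cdot\nu,\tag{2.3.1}
\]
where $c_2(T_V)\cdot X=O(d)$, being the integral over $X$ of a fixed form.
Hence
\[
2\nu^2-3X^2=\bigl(3c_2(T_X)-K_X^2\bigr)-3c_2(T_V)\cdot X-q\,\nu\cdot H+q^2d.
\]
If $X$ is not ruled, or is a plane, then $3c_2(T_X)-K_X^2\ge0$, by the
Miyaoka--Yau inequality \cite{M} and the classification of surfaces.
Otherwise $3c_2(T_X)-K_X^2\ge4-4h^1(\OO_X)\ge-4g$. So
$2\nu^2-3X^2\ge-c(g+d)$, for a constant $c$. On the other hand
\[
\sigma=X^2+\gamma(\nu\cdot H+\gamma d),\qquad
2M^2-3\sigma=2\nu^2-3X^2+5\gamma(\nu\cdot H+\gamma d),
\]
and $\nu\cdot H+\gamma d=2g-2+(\gamma-q-1)d\ge g+d$ when $\gamma\ge q+4$. So
any $\gamma\ge\max\{0,q+4,c/5\}$ for which $T_V(\gamma)$ is globally
generated will do. In $\PP^4$ the bundle $N$ is globally generated, and
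\[
2\nu^2-3X^2=3c_2(T_X)-K_X^2+5K_X\cdot H+20d\ge6g-10+15d>0.\qedhere
\]
\end{proof}

From now on $\gamma$, $\EE$, $M$, $\sigma$ are as in Lemma \ref{twist}.

\begin{lemma}\label{phi}
If $\delta=(\gamma+b)\,M\cdot H/\sigma<1$, then
\[
\varphi_b(X)\le\frac{15}{8}\cdot\frac{d^2}{\sigma}\,(1-\delta)^{-4}.
\]
In particular $\varphi_b(X)<2t$ when $\delta\le1/63$.
\end{lemma}

\begin{proof}
We have $S^iN^*(j+bi)=S^i\EE^*(j')$, with $j'=j+(\gamma+b)i$. If this bundle
has a nonzero section, then $i\sigma\le j'M\cdot H$ by Theorem \ref{key}, and
so $j'\le J=\lfloor j/(1-\delta)\rfloor$. Hence the sum which defines
$\varphi_b(X)$ is at most $\sum_ih^0(X,S^i\EE^*(J))$. Now apply (0.4.1),
where the first factor is at most $15/8$ because $2M^2\ge3\sigma$. For the
last assertion use $\sigma\ge d^2/t$ and
$\frac{15}{8}\left(\frac{63}{62}\right)^4<2$.
\end{proof}

To make $\delta$ small we use two classical theorems. Halphen's bound
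\cite{GP} says that a smooth, irreducible curve in $\PP^3$ of degree
$d>s(s-1)$ and genus $g$, lying on no surface of degree $<s$, satisfies
\[
2g-2\le\frac{d^2}{s}+(s-4)d.\tag{2.5}
\]
Roth's theorem (\cite{R}, see also \cite{CC}) says that an integral surface
in $\PP^4$ of degree $d>j^2$, whose general hyperplane section lies on a
surface of degree $j$, lies on a hypersurface of degree $j$.
\addtocounter{theorem}{1}

\begin{lemma}\label{halphen}
Let $s\ge2$ be an integer with $d>s^2$, and assume that $X$ lies on no member
of $|jH|$ with $j<s$. Then $M\cdot H/\sigma\le c/s$, where $c$ depends only
on $V$. For $V=\PP^4$ one may take $c=2$.
\end{lemma}

\begin{proof}
A general projection $V\to\PP^4$ is finite and surjective, and it embeds $X$
outside a finite set. The image of $X$ lies on no hypersurface of degree
$<s$. By Roth's theorem, its general hyperplane section lies on no surface of
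degree $<s$. So (2.5) holds, and $2g-2+4d\le2d^2/s$. The claim follows from
Lemma \ref{twist} and (2.2).
\end{proof}

We can now prove Theorem \ref{open}. Choose an integer
$\lambda\ge\max\{2,63c(\gamma+1)\}$. For $\PP^4$ we may take $\lambda=126$.
If $X$ is as in the theorem, then Lemma \ref{halphen} with $s=\lambda b$
gives $\delta\le1/63$. So by Lemma \ref{phi}
\[
\varphi_b(X)<2t.\tag{2.7}
\]
Since $X\not\subset B$, Proposition \ref{cover}(iii) applies.\qed

\section{The proof of Theorem \ref{main} in the case $n=2$}

When $X$ lies on a divisor of small degree, $M\cdot H$ is comparable with
$\sigma$, and Lemma \ref{phi} is of no use. In this case we prove a sharper
statement directly.

\begin{proposition}\label{divisor}
Assume that $X$ lies on a prime divisor $U\subset V$ of degree $\tau$, and
that $d>\tau^2$. Then

{\rm(i)} $X^2\le d^2/t+O(\tau^2d)$;

{\rm(ii)} for fixed $\tau$, one has $\varphi_0(X)\le t+o(1)$ as $d\to\infty$.
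\end{proposition}

\begin{proof}
The divisor $U$ is numerically equivalent to $uH$, with $u=\tau/t$. Let $C$
be a general hyperplane section of $X$, and $\Gamma$ a general hyperplane
section of $C$. Then $\Gamma$ consists of $d$ points on the corresponding
section $D$ of $U$, an integral curve of degree $\tau$. As $D$ has fewer than
$\tau^2$ singular points, $X$ is not contained in the singular locus of $U$.
So the equation of $U$ gives a nonzero map $N\to\OO_X(U)$. Twisting by
$\gamma$ we obtain an exact sequence
\[
0\to\OO_X(M-Q)\to\EE\to\II_W(Q)\to0,\qquad Q=U|_X+\gamma H-\Delta,
\tag{3.1.1}
\]
where $\Delta\ge0$ is a divisor and $W$ is a finite scheme. Since $\II_W(Q)$
is globally generated, $Q$ is nef and $W$ has length at most $Q^2$. Hence
$\sigma\le(M-Q)\cdot Q+Q^2=M\cdot Q$. As
$\sigma=X^2+\gamma M\cdot H-\gamma^2d$, this means
\[
X^2+M\cdot\Delta\le u\,M\cdot H+\gamma^2d .
\]
A general projection of $C$ to $\PP^3$ lies on an integral surface of degree
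$\tau$, and therefore on no surface of smaller degree. So (2.5) holds with
$s=\tau$. Together with (2.2), this gives
\[
\frac{d^2}{t}+M\cdot\Delta\ \le\ X^2+M\cdot\Delta\ \le\
u\,M\cdot H+\gamma^2d\ \le\ \frac{d^2}{t}+O(\tau^2d).\tag{3.1.2}
\]
Since $M\cdot\Delta\ge0$, we have proved (i).

For (ii) we let the constants depend on $\tau$. From (3.1.2) we get
\[
M\cdot\Delta=O(d),\qquad M\cdot H=\frac{d^2}{\tau}+O(d),\qquad
g=\frac{d^2}{2\tau}+O(d).\tag{3.1.3}
\]
We claim that
\[
\chi(\OO_X)\ge\frac{d^3}{6\tau^2}-O(d^2).\tag{3.1.4}
\]
This type of estimate is due to \cite{EP} and \cite{CD2} (compare with
\cite{BCD}, Theorem 1.1). We include the argument.

Let $h$ be the Hilbert function of $\Gamma$. For $l<d/\tau$ it agrees with
the Hilbert function of $D$, so $h(l)\ge\tau l-O(1)$ in this range. Moreover
$h$ increases strictly until it reaches $d$. Hence
\[
\sum_{l\ge1}(d-h(l))\le\frac{d^2}{2\tau}+O(d)=g+O(d).
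\]
Put $a(l)=h(0)+\dots+h(l)$. The Hilbert function of $C$ is at least $a(l)$.
The difference $h^0(\OO_C(l))-a(l)$ is nondecreasing, and for $l\gg0$ it
equals $\sum_{i\ge1}(d-h(i))-g=O(d)$. So $h^1(\II_{C}(l))=O(d)$ for all $l$,
where $\II_C$ is the ideal sheaf in $\PP^r$. This group vanishes for $l\ge d$
by \cite{GLP}. Thus, if $k_l$ is the dimension of the cokernel of
$H^0(\OO_X(l))\to H^0(\OO_C(l))$, then $\sum_{l\ge1}k_l=O(d^2)$. Also, for
$1\le l<d/\tau$, the Riemann--Roch theorem gives
\[
h^1(\OO_C(l))\ge a(l)-ld+g-1\ge\frac\tau2\Bigl(\frac d\tau-l\Bigr)^2-O(d).
\]
Summing the cohomology sequences of
$0\to\OO_X(l-1)\to\OO_X(l)\to\OO_C(l)\to0$ over $l\ge1$, we find
\[
\chi(\OO_X)=1+\sum_{l\ge1}h^1(\OO_C(l))-\sum_{l\ge1}k_l,
\]
and (3.1.4) follows.

By Noether's formula and (2.3.1), $12\chi(\OO_X)=2M^2+O(d^2)$. So (3.1.3) and
(3.1.4) give $M^2\ge(M\cdot H)^2/d-O(d^2)$. Denote by $M_0$, $\Delta_0$,
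$Q_0$ the projections of $M$, $\Delta$, $Q$ to the negative definite space
$H^\perp\subset NS(X)\otimes\mathbf R$. We have just seen that
$-M_0^2=O(d^2)$. Since $\Delta_0=-Q_0$, $Q^2\ge0$ and $Q\cdot H=O(d)$, we
also have $-\Delta_0^2=O(d)$. By the Cauchy--Schwarz inequality
\[
\frac{(M\cdot H)(\Delta\cdot H)}{d}=M\cdot\Delta-M_0\cdot\Delta_0=O(d^{3/2}),
\]
that is, $\Delta\cdot H=O(d^{1/2})$.

Now restrict (3.1.1) to $C$, which misses $W$. We see that $N|_C$ is an
extension of two line bundles, of degrees $\mu_1d$ and $\mu_2d$, with
\[
\mu_1=\frac d\tau+O(1),\qquad\mu_2=u+O(d^{-1/2}).
\]
Both are positive for large $d$. We have
$h^0(X,S^iN^*(j))\le\sum_{l\le j}h^0(C,S^iN^*(l)|_C)$, and a line bundle of
degree $e\ge0$ on $C$ has at most $e+1$ independent sections. Therefore
\[
\sum_{i\ge0}h^0(X,S^iN^*(j))\le\sum_{l=0}^{j}\
\sum_{\substack{\alpha,\beta\ge0\\ \alpha\mu_1+\beta\mu_2\le l}}
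\bigl(d(l-\alpha\mu_1-\beta\mu_2)+1\bigr).
\]
As $j\to\infty$, the right hand side is asymptotic to $dj^4/(24\mu_1\mu_2)$.
So $\varphi_0(X)\le d/(\mu_1\mu_2)=t+O(d^{-1/2})$.
\end{proof}

We turn to Theorem \ref{main}. The left inequality in (0.1.1) is (2.2).
Surfaces of bounded degree form finitely many families, so for the right one
we may assume that $d$ is large. Put $s=\lfloor d^{1/3}\rfloor$. If $X$ lies
on a member of $|jH|$ with $j<s$, then it lies on a prime divisor of degree
$\tau<st$, and Proposition \ref{divisor}(i) gives $X^2\le d^2/t+O(d^{5/3})$.
Otherwise Lemma \ref{halphen} gives $M\cdot H/\sigma=O(d^{-1/3})$. Then by
Proposition \ref{cover}(i) and Lemma \ref{phi}
\[
t\le\varphi_0(X)\le\frac{15}{8}\cdot\frac{d^2}{\sigma}\,
\bigl(1+O(d^{-1/3})\bigr).
\]
Since $X^2\le\sigma$, this proves (0.1.1).

Let $X$ and $Y$ have large degrees $d$ and $d'$. By (0.1.1) their primitive
parts satisfy $X_0^2\le\frac89d^2/t$ and $Y_0^2\le\frac89d'^2/t$. The
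intersection form is positive definite on primitive real $(2,2)$-classes, so
\[
X\cdot Y=\frac{dd'}{t}+X_0\cdot Y_0\ge\frac{dd'}{t}-\sqrt{X_0^2\,Y_0^2}
\ge\frac{dd'}{9t}.
\]
This is (a).

By Proposition \ref{cover}, for (b) and (c) it suffices to show that
$\varphi_0(X)<2t$ when $d$ is large. Let $\lambda$ be as in Theorem
\ref{open}. If $X$ lies on no member of $|jH|$ with $j<\lambda$, we use (2.7)
with $b=1$. Otherwise $X$ lies on a prime divisor of degree $\tau<\lambda t$,
and we use Proposition \ref{divisor}(ii).\qed

\section{The proof of Theorem \ref{main} in the case $n>2$}

Suppose that one of the assertions fails. Then its failure is witnessed by
countably many subvarieties $X_i$, together with subvarieties $Y_i$ in case
(a), or morphisms $f_i:Z_i\to V$ in case (c). As before we may assume that
each $f_i$ is finite.

Let $V'$ be a very general linear section of $V$ of dimension $4$. By
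Bertini's theorem, $V'$ and the surfaces $X_i'=X_i\cap V'$ and
$Y_i'=Y_i\cap V'$ are smooth and irreducible, and each $f_i^{-1}(V')$ is
irreducible. By the Lefschetz hyperplane theorem, $NS(V')$ has rank $1$ and
$\pi_1(V')\simeq\pi_1(V)$.

Degrees and the intersection numbers in (0.1.1) and (a) do not change when we
pass to $V'$. If $\pi_1(X_i')$ maps onto $\pi_1(V')$, then $\pi_1(X_i)$ maps
onto $\pi_1(V)$. Finally, since $V$ is smooth, every irreducible component of
$f_i^{-1}(X_i)$ has dimension $n$. So it maps onto $X_i$, and meets
$f_i^{-1}(X_i')$. Hence $f_i^{-1}(X_i)$ is connected if $f_i^{-1}(X_i')$ is.
Thus the same assertion fails on the fourfold $V'$, contrary to Section 3.
\qed

\begin{remark}
(i) Some exceptions in Theorem \ref{main} are unavoidable: a smooth quadric
fourfold contains disjoint planes.

(ii) Irreducibility cannot replace smoothness. Let $V\subset\PP^5$ be a
smooth hypersurface of degree $t\ge2$ containing a plane $\Pi$, and let $E$
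be the exceptional divisor of the blow-up of $V$ along $\Pi$. Two general
members of $|k(H-E)+H|$ meet in an irreducible surface, whose image $X$ in
$V$ has class $k^2(H^2-\Pi)+O(k)$. The class $H^2-\Pi$ has degree $t-1$ and
self-intersection $(t-1)^2$. So $tX^2/d^2\to t$ as $k\to\infty$, and (0.1.1)
fails.

(iii) The hypothesis on $NS(V)$ is needed: surfaces in different fibres of
$\PP^1\times\PP^3\to\PP^1$ are disjoint.

(iv) So is the hypothesis $n\ge2$. If $V$ is a threefold with a nontrivial
connected finite \'etale covering, then general complete intersection curves
of large degree on the covering embed in $V$, and they violate (b) and (c).
\end{remark}

\end{document}
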